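\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\TP}{\mathrm{TP}}
\newcommand{\gch}{\textsf{\textup{GCH}}}
\newcommand{\sch}{\textsf{\textup{SCH}}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bD}{\mathbb{D}}
\newcommand{\bK}{\mathbb{K}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}\newcommand{\bT}{\mathbb{T}}
\newcommand{\bU}{\mathbb{U}}\newcommand{\bX}{\mathbb{X}}
\newcommand{\bY}{\mathbb{Y}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
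\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{notation}[theo]{Notation}
\newtheorem{convention}[theo]{Convention}

\title[The tree property throughout the gap]{The tree property throughout the gap of a singular strong limit cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 03E35. Secondary: 03E05, 03E55.}

\begin{document}

\begin{abstract}
Assume $\gch$. Let $\mu$ be regular and let $\kappa>\mu$ be a supercompact cardinal with $\kappa$ many supercompact cardinals above it. We force a model in which $\kappa$ is a strong limit cardinal of cofinality $\mu$ and every regular cardinal between $\kappa$ and $\kappa^{+\kappa}$ has the tree property. The value of $2^\kappa$ can be any cardinal ${\geq}\kappa^{++}$ of cofinality ${>}\kappa$, and $\kappa$ carries both a very good scale and a bad scale. This extends a theorem of Poveda, which covers $\kappa^+$ and $\kappa^{++}$. Earlier constructions reached the first three successors of a singular strong limit cardinal.
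\end{abstract}

\maketitle

\section{Introduction}

A regular cardinal $\theta$ has the tree property, written $\TP(\theta)$, when each tree of height $\theta$ with levels of size ${<}\theta$ has a cofinal branch. This holds at $\aleph_0$ by K\"onig's lemma and fails at $\aleph_1$ by a construction of Aronszajn. Mitchell \cite{Mit} forced $\TP(\aleph_2)$ from a weakly compact cardinal. Foreman and Magidor then asked whether all regular cardinals above $\aleph_1$ can have the tree property at once.

One line of attack is to lengthen the interval on which the property holds. Abraham \cite{Abr} obtained it at $\aleph_2$ and $\aleph_3$, and Cummings and Foreman \cite{CF} at every $\aleph_n$ with $n\geq2$. Neeman \cite{Nee14} added $\aleph_{\omega+1}$, and Unger \cite{Ung16} reached all regular cardinals in $[\aleph_2,\aleph_{\omega\cdot2})$. There are also models in which many successors of singular cardinals have the tree property \cite{GH,Adk}, but they do not treat the cardinals in between.

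A second line concerns a singular strong limit cardinal $\kappa$. By Specker's theorem, $\TP(\kappa^{++})$ requires $\sch$ to fail at $\kappa$. The consistency of $\TP(\kappa^{++})$ was shown in \cite{CF}, and with large $2^\kappa$ in \cite{FHS,GP}. Following Gitik and Sharon \cite{GS}, Neeman \cite{Nee09} combined the failure of $\sch$ with $\TP(\kappa^+)$, and Sinapova \cite{Sin12} did so for uncountable cofinalities. The two properties were obtained together in \cite{Sin16}; see also \cite{SU,CHM21}. Poveda \cite{Pov} proved that $\TP(\kappa^+)$ and $\TP(\kappa^{++})$ are compatible with prescribed values of $\cof(\kappa)$ and $2^\kappa$, along with a very good and a bad scale at $\kappa$.

The two lines meet in a theorem of Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{CHM25}: consistently $\aleph_{\omega^2}$ is strong limit and all regular cardinals in $[\aleph_2,\aleph_{\omega^2+3}]$ have the tree property. As far as we know, no earlier model has the tree property at all the finite successors of a singular strong limit cardinal, or at uncountably many consecutive regular cardinals.

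We show that the two successors in Poveda's theorem can be replaced by the first $\kappa$ many.

\begin{theo}[Main Theorem]\label{main}
Assume $\gch$ and let $\mu$ be an infinite regular cardinal. Let $\langle\kappa_\xi\mid\xi<\mu\rangle$ be increasing and continuous, where $\kappa:=\kappa_0>\mu$ and all the $\kappa_{\xi+1}$ are supercompact. Put $\varepsilon:=\sup_{\xi<\mu}\kappa_\xi$ and $\delta:=\varepsilon^+$. Let $\Gamma$ be a limit ordinal and $\langle\lambda_i\mid i\leq\Gamma\rangle$ an increasing sequence such that
\begin{itemize}
\item $\lambda_0=\delta$ and each $\lambda_{i+1}$ is supercompact;
\item for limit $i$, $\nu_i:=\sup_{l<i}\lambda_l$ is singular and $\lambda_i=\nu_i^+$.
\end{itemize}
Let $\Theta\geq\lambda_1$ be a cardinal with $\cof(\Theta)\geq\delta$ that lies in no interval $(\lambda_i,\lambda_{i+1})$. Then some generic extension satisfies the following:
\begin{enumerate}
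\item $\kappa$ is strong limit and has cofinality $\mu$.
\item $\lambda_i=\kappa^{+i+1}$ for all $i\leq\Gamma$, and cardinals and cofinalities ${\geq}\lambda_\Gamma$ are unchanged.
\item $2^\kappa=\Theta$.
\item $\TP(\kappa^{+i+1})$ holds whenever $i<\Gamma$ is zero, a successor, or a limit ordinal of ground model cofinality ${<}\kappa$.
\item $\kappa$ carries a very good scale and a bad scale.
\end{enumerate}
In particular, for $\Gamma=\kappa$ the tree property holds at every regular cardinal in $(\kappa,\kappa^{+\kappa})$.
\end{theo}

The conditions on $\Theta$ say only that in the extension it is a cardinal ${\geq}\kappa^{++}$ of cofinality ${>}\kappa$. Since $\kappa$ may be chosen above any given ordinal, the gap can be prescribed and then filled entirely with the tree property.

\begin{cor}
Assume $\gch$ and a proper class of supercompact cardinals. For every infinite regular $\mu$ and every ordinal $\alpha\geq1$, some generic extension has a singular strong limit cardinal $\kappa$ of cofinality $\mu$ such that $2^\kappa=\kappa^{+\alpha+1}$ and $\TP(\theta)$ holds for every regular $\theta\in(\kappa,2^\kappa]$.
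\end{cor}

Our hypotheses are stronger than those of \cite{Pov}, where one weakly compact cardinal above $\varepsilon$ suffices. Unlike \cite{CHM25}, we do not make $\kappa$ small or treat cardinals below it. The first cardinal that clause (4) misses, however large $\Gamma$ is, is $\kappa^{+\kappa+1}$. We do not know whether the cofinality restriction in (4) can be removed.

The forcing is a long iteration in the style of \cite{Abr,CF,Nee14}, followed by Sinapova forcing. As in \cite{Ung16,CHM25}, double successors of singular cardinals are handled with Cohen subsets of a smaller regular cardinal. Here that cardinal is always $\delta$, and $\kappa$ stays supercompact until the last step. This lets $\kappa$ carry out the narrowing argument of Magidor and Shelah \cite{MS} at all the successors of singular cardinals in (4).

Section~\ref{sec:S} isolates the properties of Sinapova forcing that we use. Section~\ref{sec:branch} contains the branch lemmas, and Section~\ref{sec:R} defines the model and verifies everything except (4). Clause (4) is proved in Section~\ref{sec:above} for $i>0$ and in Section~\ref{sec:first} for $i=0$.

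\section{A review of Sinapova forcing}\label{sec:S}

Fix the objects of Theorem~\ref{main} and put $\Lambda:=\nu_\Gamma$.

\begin{convention}
The terms $\rho$-closed, $\rho$-directed closed and $\rho$-distributive refer to families of length ${<}\rho$. The last one means that no sequences of ordinals of length ${<}\rho$ are added. A set $X$ of conditions is \emph{$\rho$-directed} if each nonempty subset of size ${<}\rho$ has a lower bound in $X$. The poset $\Add(\tau,X)$ consists of the partial functions from $X$ to $2$ of size ${<}\tau$, and $\tau$ is its \emph{base}.
\end{convention}

As in \cite[\S2]{Pov}, we first pass to an extension $V_0$ in which $\kappa$ and the $\kappa_{\xi+1}$ are indestructibly supercompact \cite{Lav}, $2^{\kappa_\xi}=\kappa_\xi^+$ for all $\xi<\mu$, and $\gch$ holds from $\varepsilon$ on. This does not disturb the hypotheses on $\mu$, the $\lambda_i$ or $\Theta$. Let $G$ be $\Add(\kappa,\Theta)$-generic over $V_0$, and work in $V_0[G]$.

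Write $\kappa_x:=\otp(x\cap\kappa)$, and $x\prec y$ if $x\subseteq y$ and $\otp(x)<\kappa_y$. Sinapova forcing \cite{Sin08} is built from normal fine measures $\mathcal U_\xi$ on $\mathcal P_\kappa(\kappa_\xi)$, sets $B_\xi\in\mathcal U_\xi$, and measures $\mathcal U^\xi_{\zeta,x}$ on $\mathcal P_{\kappa_x}(x\cap\kappa_\xi)$ for $\xi<\zeta<\mu$ and $x\in B_\zeta$. We choose these as in \cite[\S2]{Pov}, absorbing into $B_\xi$ the lower bound imposed there on $\kappa_x$.

\begin{defi}
A condition in $\bS$ is a pair $p=(g,H)$ such that:
\begin{enumerate}
\item $g$ is a $\prec$-increasing function on a finite subset of $\mu$, with $g(\xi)\in B_\xi$, and $\dom(H)=\mu\setminus\dom(g)$.
\item Let $\xi\in\dom(H)$. If $\dom(g)\subseteq\xi$, then $H(\xi)\subseteq B_\xi$ and $H(\xi)\in\mathcal U_\xi$. Otherwise $H(\xi)\in\mathcal U^\xi_{\zeta,g(\zeta)}$, where $\zeta=\min(\dom(g)\setminus\xi)$.
\item $g(\xi)\prec x$ whenever $\xi\in\dom(g)$, $\xi<\zeta\in\dom(H)$ and $x\in H(\zeta)$.
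\end{enumerate}
Put $q\leq p$ if $g^q\supseteq g^p$, each new value $g^q(\xi)$ is in $H^p(\xi)$, and $H^q(\xi)\subseteq H^p(\xi)$ for $\xi\in\dom(H^q)$. Put $q\leq^*p$ if moreover $g^q=g^p$.
\end{defi}

We quote the following from \cite{Sin08}, in the form given in \cite[\S2]{Pov}. For $\mu=\omega$ see also \cite{GS,Nee09}.

\begin{theo}\label{quoted}
Given $p\in\bS$, each sentence of the forcing language is decided by some $q\leq^*p$. If $S\subseteq\bS$ is generic, then in $V_0[G][S]$ the cardinal $\kappa$ is strong limit of cofinality $\mu$, $\kappa^+=\delta$, $2^\kappa=\Theta$, and $\kappa$ carries a very good scale and a bad scale.
\end{theo}

Let $\mathfrak m^p:=\max\dom(g^p)$, or $-1$ if $g^p=\emptyset$. The \emph{lower part} of $p$ is its restriction to the coordinates ${\leq}\mathfrak m^p$. As $\kappa$ is inaccessible, fewer than $\kappa$ lower parts share a given top point. So at most $\kappa_\xi^{<\kappa}\leq\kappa_{\xi+1}$ lower parts have $\mathfrak m^p=\xi$. Code these injectively by ordinals in $[\kappa_\xi,\kappa_{\xi+1})$, and code the empty lower part by $0$.

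\begin{notation}
$h(p)<\varepsilon$ is the code of the lower part of $p$, and $\bS_s:=\{p\in\bS\mid h(p)=s\}$. Thus $h(p)<\kappa_\xi$ if and only if $\mathfrak m^p<\xi$.
\end{notation}

\begin{lemma}\label{S}
The following hold in $V_0[G]$, and in each outer model with the same ${<}\delta$-sequences.
\begin{enumerate}
\item Each $\bS_s$ is $\kappa$-directed. Hence $\bS$ is $\delta$-cc.
\item If $p,q$ are compatible and $h(p),h(q)<\kappa_\xi$, then they have a common extension $r$ with $h(r)<\kappa_\xi$.
\item For each $p$ there is $Y\in[\varepsilon]^{<\kappa}$ with this property: if $\vartheta<\kappa$ and $p\Vdash\dot\iota<\vartheta$, then some $q\leq p$ with $h(q)\in Y$ decides $\dot\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in $V_0[G]$. For (1), intersect the measure one sets above the common lower part.

If $g^q(\zeta)=g^r(\zeta)$ or $\zeta=-1$, let $[q,r]_\zeta$ be the condition that agrees with $q$ on coordinates ${\leq}\zeta$ and with $r$ on the others. For (2), suppose $\zeta:=\mathfrak m^p\geq\mathfrak m^q$ and $r\leq p,q$. Obtain $p'$ from $p$ by intersecting its sets above $\zeta$ with those of $q$. Then $[r,p']_\zeta$ is as required.

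For (3), put $\zeta:=\mathfrak m^p$ and $Y:=\{h(q)\mid q\leq p,\ \mathfrak m^q=\zeta\}$. For $s\in Y$ and $\iota<\vartheta$ choose, if possible, $r_{s,\iota}\leq p$ in $\bS_s$ deciding ``$\dot\iota=\iota$''. Obtain $p^*\leq^*p$ by intersecting the sets of $p$ above $\zeta$ with those of all the $r_{s,\iota}$. Take $q\leq p^*$ and $\iota$ with $q\Vdash\dot\iota=\iota$. Some $q'\leq^*[q,p^*]_\zeta$ decides ``$\dot\iota=\iota$'', so $r:=r_{h(q'),\iota}$ is defined. Since $[r,q]_\zeta$ extends both $r$ and $q$, we get $r\Vdash\dot\iota=\iota$.

The three statements only involve antichains and other subsets of $\bS$ of size ${<}\delta$, so they persist in the outer models.
\end{proof}

\section{Branch lemmas}\label{sec:branch}

\begin{convention}
Branches are cofinal and downward closed, and $b(\alpha)$ is the node of $b$ on level $\alpha$. When $\theta=\chi^+$ in the model at hand, we assume of each $\theta$-tree, or name for one, that level $\alpha$ is a subset of $\{\alpha\}\times\chi$ containing $(\alpha,0)$. Given a name $\dot b$ for a branch, a node $x$ is \emph{possible for $q$} if some extension of $q$ forces $x\in\dot b$.
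\end{convention}

\begin{fact}\label{facts}
Let $\rho$ be regular and uncountable.
\begin{enumerate}
\item \textup{(Easton)} If $\bK$ is $\rho$-cc and $\bQ$ is $\rho$-closed, then $\bK$ is $\rho$-cc after forcing with $\bQ$, and $\bQ$ is $\rho$-distributive after forcing with $\bK$. For each $\bK\times\bQ$-name $\dot y$ for an ordinal, densely many $q\in\bQ$ satisfy $(1,q)\Vdash\dot y=\dot x$ for some $\bK$-name $\dot x$.
\item \textup{(\cite{Ung13})} If $\bK\times\bK$ is $\rho$-cc, then $\bK$ adds no branch to a tree of height $\rho$.
\item If $\bK$ is $\rho$-cc, $\cof(\theta)\geq\rho$, $J\subseteq\theta$ is unbounded and $p_\alpha\in\bK$ for $\alpha\in J$, then some condition forces that unboundedly many $p_\alpha$ are in the generic filter.
\end{enumerate}
\end{fact}

For (3), note that otherwise the chain condition would give a single bound below $\theta$ for all generic filters. The next lemma is a form of Kurepa's theorem on narrow trees.

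\begin{lemma}\label{kurepa}
Let $\sigma<\theta$ be infinite regular cardinals, $T$ a tree of height $\theta$, and suppose $q$ forces that $\dot b$ is a new branch of $T$. Then every sufficiently high level has at least $\sigma$ nodes possible for $q$. In particular, $\sigma$-cc forcing adds no branch to $T$.
\end{lemma}

\begin{proof}
The possible nodes form a subtree $T'$ in which each node has extensions on all higher levels. As $\dot b$ is new, each node also has two incomparable extensions in $T'$. The sizes of the levels of $T'$ do not decrease, so suppose that all are ${<}\sigma$. Choose increasing $\langle\alpha_\eta\mid\eta\leq\sigma\rangle$ so that each node of $T'$ on level $\alpha_\eta$ has two extensions in $T'$ on level $\alpha_{\eta+1}$. Fix $x\in T'$ on level $\alpha_\sigma$. For each $\eta<\sigma$, some node of $T'$ on that level agrees with $x$ at $\alpha_\eta$ but not at $\alpha_{\eta+1}$. These $\sigma$ nodes are distinct, a contradiction.
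\end{proof}

Case (a) below is Unger's \cite[Lemma 6]{Ung12}. Case (b) is a version of \cite[Theorem 2.1]{MS} in which the bound on the size of $\bK$ is weakened to a chain condition.

\begin{lemma}\label{closed}
Let $\rho\leq\chi$ be cardinals with $\rho$ regular and uncountable. Assume that either
\textup{(a)} $2^\tau>\chi$ for some $\tau<\rho$, or \textup{(b)} $\cof(\chi)<\rho$.
Let $\bK$ be $\rho$-cc and $\bQ$ be $\rho$-closed. Then, over an extension by $\bK$, the poset $\bQ$ adds no branch to any $\chi^+$-tree.
\end{lemma}

\begin{proof}
Suppose otherwise. Working below a condition, assume that $\bK\times\bQ$ forces $\dot b$ to be a branch of the $\bK$-name $\dot T$ that is not in the extension by $\bK$. Call $q,q'\in\bQ$ \emph{$\alpha$-apart} if $\bK$ forces that no node of level ${\geq}\alpha$ is possible for both. In case (a), call $\sigma$ \emph{admissible} if $\sigma=2$. In case (b), call $\sigma$ admissible if it is a regular cardinal in $(\rho,\chi)$.

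\begin{claim}
If $\sigma$ is admissible, each $q\in\bQ$ has $\sigma$ extensions that are pairwise $\alpha$-apart, for some $\alpha<\chi^+$.
\end{claim}

\begin{proof}[Proof of claim]
For all $\xi<\sigma$ at once, we build a decreasing sequence $\langle q^\eta_\xi\mid\eta<\rho\rangle$ below $q$ and an antichain $E_\xi\subseteq\bK$, initially empty. At limits we take lower bounds. At step $\eta$, use Lemma~\ref{kurepa} and the chain condition to find $\alpha_\eta$, above the earlier levels, such that $\bK$ forces each $q^\eta_\xi$ to have at least $\sigma$ possible nodes on level $\alpha_\eta$.

By recursion on $\xi$ we now choose $q^{\eta+1}_\xi\leq q^\eta_\xi$ and a $\bK$-name $\dot x^\eta_\xi$ with $(1,q^{\eta+1}_\xi)\Vdash\dot b(\alpha_\eta)=\dot x^\eta_\xi$. If $E_\xi$ is already maximal, we just apply Fact~\ref{facts}(1). If not, the choice of $\alpha_\eta$ gives $k\in\bK$ incompatible with all members of $E_\xi$, and $q'\leq q^\eta_\xi$, such that
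\[(k,q')\Vdash\dot b(\alpha_\eta)\notin\{\dot x^\eta_\zeta\mid\zeta<\xi\}.\]
Add $k$ to $E_\xi$ and apply Fact~\ref{facts}(1) below $q'$.

Each $E_\xi$ becomes maximal at some step below $\rho$. By admissibility there is $\eta<\rho$ such that $\sigma$ many $E_\xi$ are maximal before step $\eta$. The corresponding $q^\eta_\xi$ are pairwise $\alpha_\eta$-apart: for $\zeta<\xi$, this is witnessed by $E_\xi$.
\end{proof}

There is a sequence $\langle\sigma_\zeta\mid\zeta<\tau\rangle$ of admissible cardinals with $\tau<\rho$ and product ${>}\chi$; in case (b) this follows from K\"onig's theorem. Take $\tau$ least. Then the members of $\prod_{\zeta<\tau}\sigma_\zeta$ have at most $\chi$ proper initial segments altogether. Assign conditions $q_t$ to these segments $t$, using the claim at successors and closure at limits. Let $\alpha^*<\chi^+$ bound all the levels used. Taking a lower bound along each member of the product yields $\chi^+$ conditions that are pairwise $\alpha^*$-apart. So $\bK$ forces level $\alpha^*$ to have size at least $\chi^+$, a contradiction.
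\end{proof}

At $\kappa^+$ we shall not have enough closure for Lemma~\ref{closed}. The following substitute adapts the splitting arguments of \cite{Sin16,SU,CHM25} to arbitrary cofinality. Recall that $\cof(\varepsilon)=\mu$ and $\delta=\varepsilon^+$.

\begin{lemma}\label{distributive}
Let $\bP=\bigcup_{s<\varepsilon}\bP_s$, where each $\bP_s$ is $\mu^+$-directed. Let $\bQ$ be $\mu^+$-closed and $\delta$-distributive. Then, over an extension by $\bP$, the poset $\bQ$ adds no branch to any $\delta$-tree.
\end{lemma}

\begin{proof}
Let $N$ be the ground model. Working below a condition, suppose that $\bP\times\bQ$ forces $\dot b$ to be a branch of the $\bP$-name $\dot T$ that is not in the extension by $\bP$. Call $(p_0,q_0)$ and $(p_1,q_1)$ \emph{$\alpha$-separated} if there are no $p\leq p_0,p_1$, $q'_0\leq q_0$, $q'_1\leq q_1$ and node $x$ of level ${\geq}\alpha$ such that both $(p,q_0')$ and $(p,q_1')$ force $x\in\dot b$. This persists when the conditions are strengthened. Say that $s$ is \emph{wide at $q$} if, for some $\alpha<\delta$, there are $\varepsilon$ pairwise $\alpha$-separated conditions $(p,q')$ with $p\in\bP_s$ and $q'\leq q$.

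\begin{claim}
For every $q\in\bQ$, some $s$ is wide at $q$.
\end{claim}

\begin{proof}[Proof of claim]
Let $Q\ni q$ be generic. In $N[Q]$ choose $p_\eta\in\bP$, $q_\eta\leq q$, $r_\eta\in Q$ and $\alpha_\eta>\beta_\eta:=\sup_{\zeta<\eta}\alpha_\zeta$, for $\eta<\delta$, so that $(p_\eta,q_\eta)$ and $(p_\eta,r_\eta)$ decide $\dot b(\beta_\eta)$ in the same way and $\dot b(\alpha_\eta)$ in different ways. This is possible because, $\dot b$ being new, the suitable $r_\eta$ are dense below $q$.

Let $\zeta<\eta$, let $P\subseteq\bP$ be any generic filter over $N[Q]$ containing $p_\zeta$ and $p_\eta$, and let $b$ interpret $\dot b$ by $P\times Q$. Over $N[P]$, the condition $q_\eta$ forces $b(\beta_\eta)\in\dot b$ and hence $b(\alpha_\zeta)\in\dot b$, while $q_\zeta$ forces $b(\alpha_\zeta)\notin\dot b$. Thus $(p_\zeta,q_\zeta)$ and $(p_\eta,q_\eta)$ are $\alpha_\zeta$-separated. Choose $\varepsilon$ indices $\eta$ for which $p_\eta$ lies in a single $\bP_s$. The set of corresponding pairs belongs to $N$ by distributivity.
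\end{proof}

Next, there are $s$ and $q^*$ such that $s$ is wide at every $q\leq q^*$. Otherwise a generic filter contains, for each $s$, a condition $q_s$ at which $s$ is not wide. The sequence $\langle q_s\mid s<\varepsilon\rangle$ is in $N$, and some $q$ forces all its members into the generic filter. Let $s$ be wide at $q$. Every extension of $q$ is compatible with $q_s$, so the witnesses can be strengthened to show that $s$ is wide at $q_s$. This is absurd.

Let $\tau\leq\mu$ be least with $\varepsilon^\tau>\varepsilon$. For $t\in{}^{<\tau}\varepsilon$ build $q_t\leq q^*$, decreasing as $t$ grows, and $p_{t^\frown\eta}\in\bP_s$, so that the pairs $(p_{t^\frown\eta},q_{t^\frown\eta})$ for $\eta<\varepsilon$ are pairwise $\alpha_t$-separated. There are only $\varepsilon$ sequences $t$, so $\alpha^*:=\sup_t\alpha_t<\delta$. For $f\in{}^\tau\varepsilon$, directedness and closure give $(p_f,q_f)$ below all the pairs along $f$, and we may assume that it decides $\dot b(\alpha^*)$. Some $f\neq f'$ yield the same node and have $p_f,p_{f'}$ in the same $\bP_{s'}$. Then $p_f$ and $p_{f'}$ are compatible, which contradicts separation at the point where $f$ and $f'$ split.
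\end{proof}

The last lemma is the narrowing step of \cite{MS}, applied to names as in \cite{Nee09,Sin12}.

\begin{lemma}\label{narrow}
Work in a model as in Lemma~\ref{S} in which $\kappa$ is supercompact. Let $\chi\geq\varepsilon$ be a cardinal with $\cof(\chi)<\kappa$, let $\theta=\chi^+$, and let $p\in\bS$ force that $\dot T$ is a $\theta$-tree. There are $\sigma<\chi$ and an unbounded $J\subseteq\theta$ such that, for all $\alpha<\beta$ in $J$, some $q\leq p$ with $h(q)<\sigma$ forces $(\alpha,\xi)<_{\dot T}(\beta,\zeta)$ for some $\xi,\zeta<\sigma$.
\end{lemma}

\begin{proof}
Fix $\langle\sigma_\iota\mid\iota<\cof(\chi)\rangle$ cofinal in $\chi$, with $\sigma_\iota=\kappa_\iota$ if $\chi=\varepsilon$ and $\sigma_\iota\geq\varepsilon$ otherwise. For $\alpha<\eta<\theta$, let $\dot\iota_{\alpha\eta}$ name the least $\iota$ such that some $q\leq p$ in the generic filter, with $h(q)<\sigma_\iota$, forces $(\alpha,\xi)<_{\dot T}(\eta,0)$ for some $\xi<\sigma_\iota$. Take $Y$ from Lemma~\ref{S}(3), and choose $r_{\alpha\eta}\leq p$ with $h(r_{\alpha\eta})\in Y$ forcing a value $\iota_{\alpha\eta}$ for $\dot\iota_{\alpha\eta}$.

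Let $D$ be a uniform $\kappa$-complete ultrafilter on $\theta$. For each $\alpha$, the pair $(h(r_{\alpha\eta}),\iota_{\alpha\eta})$ is constant for $D$-almost all $\eta$. Let $J$ be an unbounded set of $\alpha$ with the same constant $(s,\iota)$, and put $\sigma:=\sigma_\iota$.

Given $\alpha<\beta$ in $J$, choose $\eta$ that gives the value $(s,\iota)$ for both. Then $r_{\alpha\eta}$ and $r_{\beta\eta}$ are compatible. A generic filter containing both provides compatible conditions below $p$, with codes ${<}\sigma$, that force respectively $(\alpha,\xi)<_{\dot T}(\eta,0)$ and $(\beta,\zeta)<_{\dot T}(\eta,0)$, where $\xi,\zeta<\sigma$. By Lemma~\ref{S}(2) they have a common extension $q$ with $h(q)<\sigma$, and $q$ is as required.
\end{proof}

\section{The main forcing construction}\label{sec:R}

Extend $V_0$ to a model $V$ by the Laver iteration on the interval $(\delta,\Lambda)$. This iteration is $\delta$-directed closed, has size at most $\lambda_\Gamma$, and preserves every $\lambda_i$. By \cite[\S4]{Nee14} and \cite[\S2.2]{CHM25}, it can be arranged that $V$ contains \emph{indestructible Laver functions} $\ell_i\colon\lambda_{i+1}\to V_{\lambda_{i+1}}$ for $i<\Gamma$. That is, for each $x\in V$ and each cardinal $\Omega\geq\lambda_{i+1}$, every $\lambda_{i+1}$-directed closed extension of $V$ has an $\Omega$-supercompactness embedding $j$ with $\crit(j)=\lambda_{i+1}$ and $j(\ell_i)(\lambda_{i+1})=x$.

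\begin{notation}
Work in $V$. For $i<\Gamma$ put $I_i:=[\lambda_i,\lambda_{i+1})$ and
\[\tau_0:=\kappa,\qquad\tau_{i+1}:=\lambda_i,\qquad\tau_i:=\delta\ \text{ for limit }i.\]
A \emph{Cohen product} is a full support product of posets $\Add(\tau,X_\tau)$, computed in $V$, with distinct bases $\tau\in\{\kappa\}\cup\{\lambda_i\mid i<\Gamma\}$. Up to isomorphism, the product of two Cohen products is again one. Let $\bA$ be the Cohen product with $X_\tau=\bigcup\{I_i\mid\tau_i=\tau\}$. We view its conditions as partial functions from $\Lambda$ to $2$, and write $\bA\res X$ for the set of those with domain contained in $X$.
\end{notation}

\begin{defi}[Main forcing]
We define $\bR_\beta$ by recursion on $\beta\leq\Lambda$. For $\alpha\in I_i$, let $\dot\bD_\alpha:=\ell_i(\alpha)$ if this is an $\bR_\alpha$-name for a $\lambda_i$-directed closed poset, and let $\dot\bD_\alpha$ be trivial otherwise. A condition in $\bR_\beta$ is a pair $(a,u)$ such that:
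\begin{enumerate}
\item $a\in\bA\res\beta$;
\item $u$ is a function, $\dom(u)\subseteq\beta\cap\bigcup_iI_i$, and $|\dom(u)\cap I_i|<\lambda_i$ for all $i$;
\item each $u(\alpha)$ is an $\bR_\alpha$-name for an element of $\dot\bD_\alpha$, of least rank among the names forced equal to it.
\end{enumerate}
Put $(a',u')\leq(a,u)$ if $a'\supseteq a$, $\dom(u')\supseteq\dom(u)$, and
\[(a',u')\res\alpha\Vdash_{\bR_\alpha}u'(\alpha)\leq u(\alpha)\quad\text{for all }\alpha\in\dom(u).\]
Finally, $\bR:=\bR_\Lambda$.
\end{defi}

Each $\bR_\beta$ is a complete suborder of $\bR$, with restriction as a projection, and $|\bR_\beta|<\lambda_{i+1}$ for $\beta\in I_i$. Choosing lower bounds coordinate by coordinate shows that $\bR$ is $\kappa$-directed closed. For a generic $R\subseteq\bR$, we write $R_\beta$ and $A$ for the induced filters on $\bR_\beta$ and $\bA$.

\subsection{Term forcing}

Let $\bT$ be the set of second coordinates $u$, with $u'\leq u$ if $\dom(u')\supseteq\dom(u)$ and $\Vdash_{\bR_\alpha}u'(\alpha)\leq u(\alpha)$ for all $\alpha\in\dom(u)$. Then $\bT=\prod_{i<\Gamma}\bT_i$, where $\bT_i:=\bT\res I_i$ is $\lambda_i$-directed closed.

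Call a generic extension of $V$ \emph{tame} if it can be further extended to an extension of $V$ by $\bT\times\bC$, for some Cohen product $\bC$. Forcing with a Cohen product preserves tameness, and tame models have the same ${<}\kappa$-sequences as $V$.

\begin{lemma}\label{tame}
Let $N$ be tame and $i\leq\Gamma$.
\begin{enumerate}
\item Each set of ordinals in $N$ of order type ${<}\lambda_i$ is covered by a set in $V$ of size ${<}\lambda_i$. So $\lambda_i$ is regular in $N$.
\item Each poset that is $\lambda_i$-closed in $V$ is $\lambda_i$-distributive in $N$.
\item Each Cohen product with finitely many bases, all ${<}\lambda_i$, is $\lambda_i$-cc in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements pass to intermediate models, so assume that $N$ is an extension by $\bT\times\bC$.

Suppose $i$ is zero or a successor. Write $\bT\times\bC=\bX\times\bY$, where $\bX$ collects the $\bT_l$ with $l<i$ and the Cohen factors with base ${<}\lambda_i$. Then $\bY$ is $\lambda_i$-closed. Also $\bX$ is $\lambda_i$-cc. This is clear for $i=0$. For $i=l+1$, conditions in $\bX$ have domains of size ${\leq}\lambda_l$, each coordinate has fewer than $\lambda_i$ possible values, and $\lambda_i$ is inaccessible, so the $\Delta$-system lemma applies. Now Fact~\ref{facts}(1) gives (1). It also gives (2) and (3), after absorbing the given poset into $\bY$ or $\bX$ respectively.

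Suppose $i$ is a limit. Then (3) follows from the successor case. For (2), the poset adds no sequences of length ${<}\nu_i$, hence none of length $\nu_i$, since $\nu_i$ is singular. For (1), split the set into $\cof^V(\nu_i)$ pieces of size ${<}\nu_i$, and cover each piece by a set in $V$ of size ${<}\nu_i$. Then cover the family of these covers by a family in $V$ of fewer than $\nu_i$ such sets, and take its union.
\end{proof}

The following relative term forcings, and their quotients, go back to \cite{CF,Nee14}.

\begin{defi}
Let $\beta\in I_i$ and $\beta<\gamma\leq\Lambda$. In $V[R_\beta]$, let $\bU_{\beta,\gamma}$ be the set of $u\in\bT$ with $\dom(u)\subseteq[\beta,\gamma)$. Put $u'\leq u$ if $\dom(u')\supseteq\dom(u)$ and there is $r\in R_\beta$ with $r\Vdash_{\bR_\alpha}u'(\alpha)\leq u(\alpha)$ for all $\alpha\in\dom(u)$. In $V[R_\gamma]$, let $\bQ_{\beta,\gamma}$ be the suborder $\{u\in\bU_{\beta,\gamma}\mid(\emptyset,u)\in R_\gamma\}$.
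\end{defi}

\begin{lemma}\label{terms}
Let $\beta,\gamma,i$ be as above, and let $\rho$ be the least base of $\bA\res[\beta,\gamma)$.
\begin{enumerate}
\item $(\bR_\beta*\dot\bU_{\beta,\gamma})\times\bA\res[\beta,\gamma)$ projects naturally onto $\bR_\gamma$, and its generic extensions are tame. The quotient is equivalent to $\bQ_{\beta,\gamma}$.
\item $\bU_{\beta,\gamma}$ is $\lambda_i$-directed closed in $V[R_\beta]$.
\item $\bQ_{\beta,\gamma}$ is $\rho$-closed in $V[R_\gamma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define $\leq^\beta$ on $\bR_\gamma$ like $\leq$, but with $(a',u')\res\min(\alpha,\beta)$ in place of $(a',u')\res\alpha$. Then $(\bR_\gamma,\leq^\beta)$ embeds densely into the poset of (1), while $\leq^0$ is the order of $(\bA\times\bT)\res\gamma$ and $\leq^\gamma$ is $\leq$.

Suppose $(a',u')\leq^\beta(a,u)$. For $\alpha\in\dom(u)$, let $u''(\alpha)$ name $u'(\alpha)$ if $u'(\alpha)\leq u(\alpha)$, and $u(\alpha)$ otherwise. Elsewhere let $u''$ agree with $u'$. Then $(a',u'')\leq^0(a,u)$, and by induction on the coordinates $(a',u'')$ is $\leq^\beta$-equivalent to $(a',u')$. The same holds with $\gamma$ for $\beta$. So the identity is a projection from $\leq^0$ to $\leq^\beta$, and from $\leq^\beta$ to $\leq$.

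Finally, $(a,u)\in R_\gamma$ if and only if $(a,u)\res\beta\in R_\beta$, $a\res[\beta,\gamma)\in A$ and $u\res[\beta,\gamma)\in\bQ_{\beta,\gamma}$. The first two components range over filters, so $(a,u)\mapsto u\res[\beta,\gamma)$ is a dense embedding of the quotient into $\bQ_{\beta,\gamma}$.

(2) Let $\{u_\xi\mid\xi<\eta\}$ be directed, where $\eta<\lambda_i$, and fix $\bR_\beta$-names $\dot u_\xi$. There is $d\in V$ containing all the domains, with $|d\cap I_l|<\lambda_l$ for every $l$. For $l=i$ use Lemma~\ref{tame}(1). For $l>i$ take the union over all possible values of the names, using $|\bR_\beta|<\lambda_l$. Let $r\in R_\beta$ force that the family is directed, with domains contained in $d$. For $\alpha\in d$, the condition $r$ forces in $\bR_\alpha$ that the values of the $\dot u_\xi(\alpha)$, where defined, form a directed subset of $\dot\bD_\alpha$. Let $w(\alpha)$ name a lower bound. Then $w\leq u_\xi$, as witnessed by any extension of $r$ in $R_\beta$ that decides $\dot u_\xi$.

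(3) Let $\langle u_\xi\mid\xi<\eta\rangle$ be decreasing in $\bQ_{\beta,\gamma}$, where $\eta<\rho$. Let $U$ be generic for $\bQ_{\beta,\gamma}$. Since $\rho\leq\lambda_i$, clause (2) and Lemma~\ref{tame}(2) show that $V[R_\beta][U][A\res[\beta,\gamma)]$ has the same ${<}\rho$-sequences as $V[R_\beta]$. By (1), for each $\xi$ there is $v_\xi\in U$ that lies coordinatewise below $u_\xi$ once the names are interpreted by $R_\gamma$. Both sequences are in $V[R_\beta]$. By closure and genericity, the $v_\xi$ have a lower bound $v\in U$.

Fix $\bR_\beta$-names $\dot u_\xi$. Take $r\leq(\emptyset,v)$ in $R_\gamma$ forcing that the $\dot u_\xi$ decrease in $\dot\bU_{\beta,\gamma}$ and that $v$ is interpreted coordinatewise below all of them. The first assertion is already forced by $r\res\beta$. For $\alpha\in\dom(v)$, let $w(\alpha)$ name $v(\alpha)$ if this is a lower bound of the $\dot u_\xi(\alpha)$, and otherwise some lower bound, if there is one. As in (2), $w\leq u_\xi$ for all $\xi$. Moreover $r\res\alpha\Vdash w(\alpha)=v(\alpha)$ for all $\alpha\in\dom(v)$. So $r\leq(\emptyset,w)$, and $w\in\bQ_{\beta,\gamma}$.
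\end{proof}

\subsection{The model}

Let $\bA^*:=\Add(\kappa,\Theta)$, let $R\times A^*$ be generic for $\bR\times\bA^*$ over $V$, and put
\[W:=V[R][A^*],\qquad G:=(A\res I_0)\times A^*.\]
Then $\kappa$ is supercompact in $W$. Since $\Theta\geq\lambda_1$, we may regard $G$ as $\Add(\kappa,\Theta)$-generic over $V_0$. Let $\bS\in V_0[G]$ be the forcing of Section~\ref{sec:S}. The final model is $W[S]$, where $S\subseteq\bS$ is generic over $W$.

Note that $\bR_\delta$ is trivial and $\bU_{\delta,\Lambda}=\bT$. Hence forcing with $\bQ_{\delta,\Lambda}$ over $W$ produces a model
\begin{equation}\label{Wprime}
W'=V'[G],\quad\text{where $V'$ is a $\delta$-directed closed extension of $V_0$.}
\end{equation}
Here $V'$ is an extension of $V$ by $\bT\times\bA\res[\lambda_1,\Lambda)$. By Easton's lemma, $V_0[G]$, $W$ and $W'$ have the same ${<}\delta$-sequences. So Lemma~\ref{S} holds in all of them.

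\begin{prop}
$W[S]$ satisfies clauses \textup{(1), (2), (3)} and \textup{(5)} of Theorem~\ref{main}.
\end{prop}

\begin{proof}
The model $W$ is tame, so each $\lambda_i$ is regular there. By Solovay's theorem $|\bR|\leq2^\Lambda=\lambda_\Gamma$ in $V$, and $\bA^**\dot\bS$ is $\delta$-cc in $V[R]$. Thus the $\lambda_i$ and all cardinals and cofinalities ${\geq}\lambda_\Gamma$ are preserved in $W[S]$. As $\ell_i$ is a Laver function, $\dot\bD_\alpha$ names $\Col(\lambda_i,\alpha)$ for unboundedly many $\alpha\in I_i$. So $\lambda_{i+1}=\lambda_i^+$ already in $V[R_{\lambda_{i+1}}]$.

Since $\Add(\kappa,\Theta)*\dot\bS$ is $\delta$-cc in $V_0$, Easton's lemma and \eqref{Wprime} show that $V_0[G][S]$ and $W[S]$ have the same ${<}\delta$-sequences. With Theorem~\ref{quoted}, this gives (1), (2) and (3). It also shows that the two scales remain scales, with the same good and very good points.

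It remains to see that a stationary set $E\subseteq\delta$ of $V_0[G][S]$ stays stationary. Each club of $\delta$ in $V'[G][S]$ contains a club of $V'$. Take a name $\dot C\in V_0$ for the latter, and any condition in the $\delta$-closed forcing leading to $V'$. Working in $V_0$, a decreasing $\delta$-sequence below that condition decides the initial segments of $\dot C$ and so determines a club. This club meets $E$. Hence densely many conditions force $\dot C\cap E\neq\emptyset$.
\end{proof}

\section{$\TP(\kappa^{+i+1})$ holds for $i>0$}\label{sec:above}

Let $i>0$ be as in Theorem~\ref{main}(4), and write $\theta:=\lambda_i=(\chi^+)^W$. Suppose that $p\in\bS$ forces over $W$ that $\dot T$ is a $\theta$-tree. We shall find an extension of $p$ forcing that $\dot T$ has a branch. Choose parameters $k,\gamma,\rho$ as follows.
\begin{itemize}
\item \emph{Successor case.} Let $k$ satisfy $i=k+1$, and put $\gamma:=\lambda_{k+2}$ and $\rho:=\lambda_k$.
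\item \emph{Limit case.} Here $\chi=\nu_i$ has cofinality ${<}\kappa$. Take $\sigma$ and $J$ from Lemma~\ref{narrow} in $W$. Choose $0<k<i$ with $\sigma<\lambda_k$, and put $\gamma:=\Lambda$ and $\rho:=\delta$.
\end{itemize}
Put $\lambda:=\lambda_{k+1}$. In both cases $\delta\leq\rho\leq\lambda_k<\lambda\leq\theta$, and $\rho$ is the least base of $\bA\res[\lambda,\gamma)$. Let
\[\bar W:=V[R_\gamma][A\res[\gamma,\Lambda)][A^*].\]

We may assume that $\dot T\in\bar W$. In the limit case $\bar W=W$. In the successor case, $W$ is contained in an extension of $\bar W$ by $\bU_{\gamma,\Lambda}$. By Lemmas~\ref{tame} and~\ref{terms}, this poset is $\gamma$-closed in the extension of $V[R_\gamma]$ by the Cohen factors with base ${\geq}\gamma$, and the remaining Cohen factors are $\gamma$-cc there. So it is $\gamma$-distributive over $\bar W$. Since $\bS$ is $\delta$-cc, a nice name for the tree has size at most $\theta<\gamma$, and therefore lies in $\bar W$.

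\subsection{Lifting an embedding}

Split $\bA\res[\lambda,\Lambda)\times\bA^*$ as $\bA^+\times\bA^-$, where $\bA^+$ collects the factors with base ${\geq}\lambda$. The bases of $\bA^-$ are among $\kappa,\delta,\lambda_k$. Put $V^+:=V[A^+]$ and $\bU:=\bU_{\lambda,\gamma}$. As $\bA^+$ is $\lambda$-distributive over tame models, Lemma~\ref{terms}(2) remains true over $V^+$ for $\beta\leq\lambda$.

Fix a cardinal $\Omega>\lambda_\Gamma+\Theta$. In $V^+$ choose an $\Omega$-supercompactness embedding $j\colon V^+\to M$ with $\crit(j)=\lambda$ and $j(\ell_k)(\lambda)=\dot\bU$. Then $j(\bR_\lambda)\res(\lambda+1)$ is equivalent to $\bR_\lambda*\dot\bU$, once we fix the single Cohen bit at $\lambda$. By Lemma~\ref{terms} and elementarity, $j(\bR_\lambda)$ below that choice is a projection of
\[(\bR_\lambda*\dot\bU*\dot\bU')\times\Add(\tau_k,(\lambda,j(\lambda))),\]
where $\dot\bU'$ names a $\lambda_k$-closed poset. By the closure of $M$, it names a $\lambda_k$-closed poset over $V^+$ as well.

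For each factor $\Add(\tau,X)$ of $\bA^-$, we have
\[j(\Add(\tau,X))\cong\Add(\tau,j[X])\times\Add(\tau,j(X)\setminus j[X]).\]
Let $\bB$ be the product of $\Add(\tau_k,(\lambda,j(\lambda)))$ and these posets $\Add(\tau,j(X)\setminus j[X])$. In $V^+$, it is isomorphic to a Cohen product with finitely many bases, all ${<}\lambda$.

Force over $\bar W$ with $\bB$, then with $\bQ_{\lambda,\gamma}$, and then with $\bU'$. Call the generic filters $B$, $U$ and $U'$. By Lemma~\ref{terms}(1),
\[\bar W[U]=V^+[R_\lambda][U\times A^-].\]
The projection above lifts $j$ to $V^+[R_\lambda]$. The set $j[U]$ belongs to $M[j(R_\lambda)]$, where it is directed and has size ${<}j(\lambda)$. So it has a lower bound in $j(\bU)$. Force with $j(\bU)$ below that bound, over $\bar W[B][U*U']$, and lift $j$ through $U$. Finally, $j[A^-]$ and the corresponding factors of $B$ give a generic filter for $j(\bA^-)$. We obtain
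\[j\colon\bar W[U]\longrightarrow M^*:=M[j(R_\lambda)][j(U)\times j(A^-)].\]

The poset $j(\bS)$ and the map $j\res\bS$ lie in $V^+[j(G)]$. As $j(\varepsilon)=\varepsilon$, the poset $j(\bS)$ is there a union of $\varepsilon$ directed sets. Each maximal antichain $E$ of $\bS$ has size ${<}\lambda$, so $j(E)=j[E]$. Consequently a generic filter $S^*\subseteq j(\bS)$ induces a generic filter $S:=j^{-1}[S^*]$ on $\bS$, and $j$ lifts once more. We take $S^*$ generic over the model containing all the filters chosen so far, and write $T$ for the interpretation of $\dot T$ by $S$.

\subsection{Finding a branch}

\begin{lemma}
The filter $S^*$ can be chosen so that $p\in S$ and $T$ has a branch $b\in M^*[S^*]$.
\end{lemma}

\begin{proof}
Since $j\res\theta\in M$, it suffices to arrange that $j(p)\in S^*$ and that, for some node $t$, the set $b:=\{x\in\theta\times\chi\mid j(x)<_{j(T)}t\}$ meets unboundedly many levels. In the successor case, $j$ fixes each level of $T$. So any $S^*\ni j(p)$ works, with $t=(\lambda,0)$.

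In the limit case, work in $M^*$. By Lemma~\ref{tame}(1) and elementarity, each set of ordinals of size ${<}\lambda_k$ is covered by such a set in $M$. Hence $\cof(\theta)\geq\lambda_k$. As $\sup j[\theta]<j(\theta)$, we can pick $\eta\in j(J)$ above $j[\theta]$. For each $\alpha\in J$ there are $q_\alpha\leq j(p)$ and $\xi_\alpha,\zeta_\alpha<j(\sigma)=\sigma$ such that
\[q_\alpha\Vdash j((\alpha,\xi_\alpha))=(j(\alpha),\xi_\alpha)<_{j(\dot T)}(\eta,\zeta_\alpha).\]
Unboundedly many $\zeta_\alpha$ have a common value $\zeta$. By Fact~\ref{facts}(3), we can choose $S^*$ to contain $q_\alpha$ for unboundedly many of these $\alpha$. Take $t=(\eta,\zeta)$.
\end{proof}

We now remove the auxiliary generic filters. As in \cite{HS}, the quotient of $j(\bS)$ is dealt with while $\theta$ is still regular, so its chain condition suffices.

\begin{lemma}
$b\in\bar W[S]$.
\end{lemma}

\begin{proof}
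\emph{Removing $j(U)$.} In $V^+[R_\lambda]$, the poset $\bU$ is $\lambda$-closed and $\bA^-*\dot\bS$ is $\lambda$-cc. Since $\theta<j(\lambda)$, elementarity and Easton's lemma give
\[b\in M[j(R_\lambda)][j(A^-)][S^*]\subseteq\bar W[B][U*U'][S^*].\]

\emph{Removing $U*U'$.} The model $\bar W[B]$ extends $V[R_\gamma]$ by Cohen factors. Let $N$ be the extension of $V[R_\gamma]$ by those with base ${\geq}\rho$, and let $\bC$ be the product of the others. Then $N$ is tame, $V^+\subseteq N$, and $\bC$ has finitely many bases. In $N$ put
\[\bK:=\bC*j(\dot\bS),\qquad\bQ:=\bQ_{\lambda,\gamma}*\dot\bU'.\]
The model $\bar W[B][U*U'][S^*]$ is an extension of $N$ by $\bK\times\bQ$. Its $\bK$-part is $\bar W[B][S^*]$, which contains $T$. We check the hypotheses of Lemma~\ref{closed} in $N$.
\begin{itemize}
\item $\bK$ is $\rho$-cc, by Lemma~\ref{tame}(3) and because $\varepsilon<\rho$.
\item $\bQ_{\lambda,\gamma}$ is $\rho$-closed in $V[R_\gamma]$, and $\bU'$ is $\rho$-closed in $V^+[R_\lambda*U]$. The models $N$ and $N[U]$ extend these two tame models, respectively, by Cohen factors with bases ${\geq}\rho$. Such factors add no ${<}\rho$-sequences, so $\bQ$ is $\rho$-closed in $N$.
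\item $\theta=\chi^+$ in $N$, and $\rho\leq\chi$. In the successor case, $\tau_k<\rho$ and $A\res I_k$ witnesses $2^{\tau_k}\geq\theta$, so (a) holds. In the limit case, $\cof(\chi)<\kappa<\rho$, so (b) holds.
\end{itemize}
Therefore $b\in\bar W[B][S^*]$.

\emph{Removing $S^*$ and $B$.} Let $\bB'$ collect the factors of $\bB$ with base ${\geq}\rho$, and let $B'$ be its generic filter. The model $\bar W[B'][S]$ lies between $N$ and its $\rho$-cc extension $\bar W[B][S^*]$. So the latter is a $\rho$-cc extension of $\bar W[B'][S]$. As $\rho<\theta$, Lemma~\ref{kurepa} gives $b\in\bar W[B'][S]$.

Since $\bB'$ adds no ${<}\delta$-sequences to $\bar W$, it adds no antichains to $\bS$. Thus $S$ and $B'$ are mutually generic over $\bar W$. By Lemmas~\ref{tame}(3) and~\ref{S}(1), $\bB'\times\bB'\times\bS$ is $\lambda$-cc in $\bar W$. Hence $\bB'\times\bB'$ is $\theta$-cc in $\bar W[S]$, and Fact~\ref{facts}(2) gives $b\in\bar W[S]$.
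\end{proof}

So some extension of $p$ forces over $\bar W$, and therefore over $W$, that $\dot T$ has a branch. This proves Theorem~\ref{main}(4) for $i>0$.

\section{$\TP(\kappa^+)$ holds}\label{sec:first}

We first find a branch over the larger model $W'$ of \eqref{Wprime}. The next proposition is essentially the theorem of Neeman \cite{Nee09} and Sinapova \cite{Sin12}. We include a version of their argument that needs only Lemma~\ref{S}, and so covers all $\mu$ and $\Theta$ at once.

\begin{prop}\label{neeman}
Over $W'$, the poset $\bS$ forces $\TP(\delta)$.
\end{prop}

\begin{proof}
Work in $W'=V'[G]$, where $\kappa$ is supercompact. Let $p$ force that $\dot T$ is a $\delta$-tree. All conditions below are extensions of $p$. For $s<\varepsilon$, write $x<_sy$ if some member of $\bS_s$ forces $x<_{\dot T}y$. As $\bS_s$ is directed, $<_s$ is a tree order that increases levels. An \emph{$s$-branch} is a downward closed $<_s$-chain that meets unboundedly many levels.

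Each $\kappa_{\xi+1}$ is supercompact in $V'$. A $\delta$-supercompactness embedding $j$ of $V'$ with that critical point lifts to $W'$ after forcing with $\Add(\kappa,j(\Theta)\setminus j[\Theta])$, which is $\kappa^+$-cc. Let $j$ be such a lift, $s<\crit(j)$, and $t$ a node of level at least $\sup j[\delta]$. Then
\[b_{s,t}:=\{x\mid j(x)\mathrel{j({<_s})}t\}\]
is a downward closed $<_s$-chain. If it is unbounded, then it belongs to $W'$, by Lemma~\ref{kurepa} applied to $<_s$ and $\kappa^+<\delta$.

Take $\sigma$ and $J$ from Lemma~\ref{narrow}, a lift $j$ with $\crit(j)>\sigma$, and $\eta\in j(J)$ above $j[\delta]$. By elementarity, each level in $J$ meets $b_{s,(\eta,\zeta)}$ for some $s,\zeta<\sigma$. As $\delta$ remains regular, one of these sets is unbounded. So there are $s_0<\varepsilon$ and an $s_0$-branch $b\in W'$.

\begin{claim}
Let $s_0<\kappa_\xi$. There are conditions $p^\xi_x\in\bS_{s_0}$, for $x\in b$, with the following property. If $x<_{s_0}y$ are in $b$, $q\leq p^\xi_x,p^\xi_y$ and $h(q)<\kappa_\xi$, then $x<_{h(q)}y$.
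\end{claim}

\begin{proof}[Proof of claim]
Take a lift $j$ with critical point $\kappa_{\xi+1}$, and $t\in j(b)$ of level at least $\sup j[\delta]$. By the $\kappa^+$-cc, there is a sequence $\langle Z_s\mid s<\kappa_\xi\rangle\in W'$ such that $Z_s$ is a set of at most $\kappa$ many $s$-branches, and $b_{s,t}\in Z_s$ whenever $b_{s,t}$ is unbounded. Distinct $s$-branches have bounded intersection. So we can choose $z\in b$ high enough that it lies in no bounded $b_{s,t}$, and in at most one member of each $Z_s$.

Let $c_s$ be the member of $Z_s$ containing $z$, or $\emptyset$ if there is none. Then $\langle c_s\mid s<\kappa_\xi\rangle\in W'$, and $c_s=b_{s,t}$ whenever $z\in b_{s,t}$. For $x\in b$ put $X_x:=\{s<\kappa_\xi\mid x\in c_s\}$. This set lies in $W'$ and is fixed by $j$.

Since $j(x),j(z),t\in j(b)$, some $r\in j(\bS_{s_0})$ forces both $j(x)$ and $j(z)$ to lie below $t$. If $q\leq r$ has code $s<\kappa_\xi$, then $x,z\in b_{s,t}$, and so $s\in X_x$. By elementarity, there is $p^\xi_x\in\bS_{s_0}$ such that every $q\leq p^\xi_x$ with $h(q)<\kappa_\xi$ has $h(q)\in X_x$. Choose these conditions in $W'$. For $x,y,q$ as in the claim, both $x$ and $y$ then belong to the $<_{h(q)}$-chain $c_{h(q)}$.
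\end{proof}

Since $\mu<\kappa$, for each $x\in b$ the conditions $p^\xi_x$ have a lower bound $p_x$. Let $x<_{s_0}y$ be in $b$. Every $q\leq p_x,p_y$ satisfies $x<_{h(q)}y$, so it is compatible with a condition forcing $x<_{\dot T}y$. Hence every common extension of $p_x$ and $p_y$ forces $x<_{\dot T}y$. By Fact~\ref{facts}(3), some extension of $p$ forces that $\{x\in b\mid p_x\in\dot S\}$ is unbounded. This set generates a branch.
\end{proof}

\begin{lemma}
$W[S]\models\TP(\kappa^+)$.
\end{lemma}

\begin{proof}
Let $T\in W[S]$ be a $\delta$-tree. Forcing over $W[S]$ with $\bQ:=\bQ_{\delta,\Lambda}$ gives a model $W'[S]$, in which $T$ has a branch by Proposition~\ref{neeman}. By Lemma~\ref{terms}(3), $\bQ$ is $\kappa$-closed in $V[R]$, and hence in $W$. It is $\delta$-distributive in $W$, because $W$ and $W'$ have the same ${<}\delta$-sequences. By Lemmas~\ref{S}(1) and~\ref{distributive}, the branch lies in $W[S]$.
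\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{thebibliography}{CHM+25}

\bibitem[Abr83]{Abr} U.~Abraham, \emph{Aronszajn trees on $\aleph_2$ and $\aleph_3$}, Ann. Pure Appl. Logic 24 (1983).

\bibitem[Adk26]{Adk} W.~Adkisson, \emph{Strong tree properties along many segments of successors of singulars}, arXiv:2608.07689.

\bibitem[CF98]{CF} J.~Cummings and M.~Foreman, \emph{The tree property}, Adv. Math. 133 (1998).

\bibitem[CHM+21]{CHM21} J.~Cummings, Y.~Hayut, M.~Magidor, I.~Neeman, D.~Sinapova and S.~Unger, \emph{The tree property at the two immediate successors of a singular cardinal}, J. Symb. Log. 86 (2021).

\bibitem[CHM+25]{CHM25} J.~Cummings, Y.~Hayut, M.~Magidor, I.~Neeman, D.~Sinapova and S.~Unger, \emph{The tree property on long intervals of regular cardinals}, arXiv:2505.08118.

\bibitem[FHS18]{FHS} S.-D.~Friedman, R.~Honzik and \v{S}.~Stejskalov\'a, \emph{The tree property at the double successor of a singular cardinal with a larger gap}, Ann. Pure Appl. Logic 169 (2018).

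\bibitem[GS08]{GS} M.~Gitik and A.~Sharon, \emph{On SCH and the approachability property}, Proc. Amer. Math. Soc. 136 (2008).

\bibitem[GH15]{GH} M.~Golshani and Y.~Hayut, \emph{The tree property on a countable segment of successors of singular cardinals}, arXiv:1512.02792.

\bibitem[GP18]{GP} M.~Golshani and A.~Poveda, \emph{The tree property at double successors of singular cardinals of uncountable cofinality with infinite gaps}, arXiv:1808.06390.

\bibitem[HS20]{HS} R.~Honzik and \v{S}.~Stejskalov\'a, \emph{Indestructibility of the tree property}, J. Symb. Log. 85 (2020).

\bibitem[Lav78]{Lav} R.~Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. 29 (1978).

\bibitem[MS96]{MS} M.~Magidor and S.~Shelah, \emph{The tree property at successors of singular cardinals}, Arch. Math. Logic 35 (1996).

\bibitem[Mit72]{Mit} W.~Mitchell, \emph{Aronszajn trees and the independence of the transfer property}, Ann. Math. Logic 5 (1972).

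\bibitem[Nee09]{Nee09} I.~Neeman, \emph{Aronszajn trees and failure of the singular cardinal hypothesis}, J. Math. Log. 9 (2009).

\bibitem[Nee14]{Nee14} I.~Neeman, \emph{The tree property up to $\aleph_{\omega+1}$}, J. Symb. Log. 79 (2014).

\bibitem[Pov19]{Pov} A.~Poveda, \emph{The tree property at first and double successors of singular cardinals with an arbitrary gap}, arXiv:1905.01232.

\bibitem[Sin08]{Sin08} D.~Sinapova, \emph{A model for a very good scale and a bad scale}, Ph.D. thesis, UCLA, 2008; also J. Symb. Log. 73 (2008).

\bibitem[Sin12]{Sin12} D.~Sinapova, \emph{The tree property and the failure of SCH at uncountable cofinality}, Arch. Math. Logic 51 (2012).

\bibitem[Sin16]{Sin16} D.~Sinapova, \emph{The tree property at the first and double successors of a singular}, Israel J. Math. 216 (2016).

\bibitem[SU18]{SU} D.~Sinapova and S.~Unger, \emph{The tree property at $\aleph_{\omega^2+1}$ and $\aleph_{\omega^2+2}$}, J. Symb. Log. 83 (2018).

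\bibitem[Ung12]{Ung12} S.~Unger, \emph{Fragility and indestructibility of the tree property}, Arch. Math. Logic 51 (2012).

\bibitem[Ung13]{Ung13} S.~Unger, \emph{Aronszajn trees and the successors of a singular cardinal}, Arch. Math. Logic 52 (2013).

\bibitem[Ung16]{Ung16} S.~Unger, \emph{The tree property below $\aleph_{\omega\cdot2}$}, Ann. Pure Appl. Logic 167 (2016).

\end{thebibliography}

\end{document}
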